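\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fL}{\mathfrak{L}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Frac}{Frac}
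\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}


\begin{document}
\title[Cyclic admissible representations of $\GL_2(F)$]{Subrepresentations and ordinary parts of cyclic admissible mod $p$ representations of $\GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/\Q_p$ be unramified of degree $f\geq 2$, with $p$ large relative to $f$. We prove that every admissible $\overline{\F}_p$-representation of $\GL_2(F)$ with a central character embeds in an admissible representation generated by one vector. It follows that the functor of ordinary parts does not preserve finite generation of admissible representations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Finiteness conditions}
A smooth complex representation of a $p$-adic reductive group that is admissible and finitely generated has finite length. Emerton conjectured the same in characteristic $p$ and proved it for $\GL_2(\Q_p)$ \cite[\S2.3]{Em}. For a finite extension $F\neq\Q_p$, the irreducible supersingular representations of $\GL_2(F)$ are not finitely presented, by theorems of Schraen \cite{Sch} and Wu \cite{Wu}. On the positive side, when $F$ is unramified, Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS2,BHHMS3} have proved, under genericity and multiplicity one hypotheses, that the representations occurring as Hecke eigenspaces in the mod $p$ cohomology of Shimura curves have finite length.

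Emerton's conjecture is a statement about subrepresentations. Admissible representations are artinian, so the conjecture says that a subrepresentation of a finitely generated admissible representation is finitely generated. This leads to a more precise problem: \emph{which representations occur inside finitely generated admissible ones?}

\subsection{Ordinary parts}
The first test case is that of parabolically induced subrepresentations. Let $B$ be a Borel subgroup with Levi factor $T$. Induction from the opposite Borel subgroup $\overline B$ has two adjoints on admissible representations. The left adjoint is a functor of coinvariants and preserves finite generation. The right adjoint is Emerton's functor $\Ord_B$ of ordinary parts \cite{Em,Vi}. It preserves admissibility, and it preserves finite length \cite{AHV}. Its complex counterpart preserves finite generation, by Bernstein's second adjointness. To our knowledge it has remained open whether $\Ord_B$ does so. This is a much weaker statement than Emerton's conjecture, since supersingular subrepresentations are invisible to $\Ord_B$.

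\subsection{Results}
Representations are smooth, with coefficients in $k=\overline{\F}_p$. We assume throughout that $F/\Q_p$ is unramified of degree $f\geq2$ and that $p>3$ is large enough, relative to $f$, for Theorem~\ref{thm:family} below to hold. We show that finite generation places no restriction on subrepresentations.

\begin{thm}\label{thm:intro}
Let $V$ be an admissible representation of $\GL_2(F)$ with a central character. Then $V$ is a subrepresentation of an admissible representation that has the same central character and is generated by a single vector.
\end{thm}

\begin{cor}\label{cor:ord}
Let $\xi$ be an admissible representation of $T$ on which the center of $\GL_2(F)$ acts by a character. There is a cyclic admissible representation $X$ of $\GL_2(F)$ such that $\xi\subseteq\Ord_B X$. In particular, $\Ord_B$ does not preserve finite generation.
\end{cor}

Of course, both statements are incompatible with Emerton's conjecture, read with coefficients in $k$. Both are false for $F=\Q_p$. We do not treat ramified fields or small primes; see Remark~\ref{rem:hyp}.

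\subsection{Overview of the construction}
Modulo its center, $\GL_2(F)$ is the amalgam of a maximal compact subgroup $K$ and the normalizer $N$ of an Iwahori subgroup $I$. As in the method of diagrams of Pa\v{s}k\={u}nas \cite{Pa04} and Breuil--Pa\v{s}k\={u}nas \cite{BP}, we make representations by gluing an action of $K$ to an action of $N$. Given representations $X$ and $\Theta$, an $I$-linear map $h\colon X\to\Theta$ can be used to alter the gluing on $X\oplus\Theta$. The result is an extension of $X$ by $\Theta$. If $X$ is finitely generated, then lifts of its generators generate some part of $\Theta$. We want this part to be everything.

We use a representation $\Omega$ obtained by patching. It is injective over $K$ and is a flat family, over a commutative local ring $A$, whose special fiber is an irreducible supersingular representation $\pi$. The proof has three steps.

First we show that there are many ways to glue $\pi$ to a $K$-injective $\Theta$, and that infinitely many of them remain independent in any given non-zero quotient of $\Theta$ (Proposition~\ref{pro:infinite}). This is a dimension count. It rests on the structure of the graded module of $\pi$ and on an asymptotic formula for spaces of homomorphisms out of arbitrary finite-dimensional representations (Proposition~\ref{pro:count}).

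Next we glue copies of $\pi$ to $\Omega$, along classes that are not torsion for the action of $A$ on the \emph{target}. Since the subrepresentations of $\Omega$ are governed by $A$, this embeds $\Omega$ in a finitely generated admissible representation.

Finally let $\Theta$ be an arbitrary $K$-injective representation. We know nothing about its subrepresentations. However, $\Omega$ is now available as a \emph{source}, and Kohlhaase's duality \cite{Ko} turns the relevant question about $\Theta$ into one about the dual of $\Omega$ (Lemma~\ref{lem:source}). Every admissible representation with a central character embeds in some $\Theta$, so the theorem follows.

\subsection{Relation to work on Iwasawa algebras}
For the regular representations of congruence quotients, Proposition~\ref{pro:count} goes back to Harris \cite{Ha}. We deduce the general case, by an argument of Stafford \cite{St}, from the fact that the relevant Iwasawa algebras have no non-zero ideals of infinite codimension. That fact is a case of a question in \cite{AB}, and it was proved for open subgroups of $\mathrm{SL}_2(\Z_p)$ by Ardakov, Wei and Zhang \cite{AWZ}. We know of no reference covering $F\neq\Q_p$, so we give a proof in \S\ref{sec:ideals}. It uses the derivations of \cite{AWZ}, and the valuations and controller subgroups of Ardakov \cite{Ar}, whose strategy it follows.

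\section{Preliminaries}

\subsection{Notation}\label{sec:notation}
Let $\cO$ be the ring of integers of $F$ and put $q=p^f$. Fix a central character $\zeta$. After an unramified twist we may assume that $\zeta(p)=1$. Our representations then factor through
\[ G=\GL_2(F)/p^{\Z}(1+p\cO), \]
whose center is $Z\simeq\F_q^\times$. Unless stated otherwise, $Z$ acts by $\zeta$. Let $K$, $K_1$, $I$, $I_1$ be the images in $G$ of $\GL_2(\cO)$, its first congruence subgroup, the upper Iwahori subgroup and the pro-$p$ Iwahori subgroup. Let $N$ be generated by $I$ and $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. Then
\[ G=K*_IN,\qquad [K:I]=q+1,\qquad [N:I]=2 . \]

The group $K_1$ is uniform and $I_1$ is torsion-free. Their Lie algebra is $\mathfrak{sl}_2(F)$, which is simple over $\Q_p$. For $U\in\{K_1,I_1\}$, the ring $k[[U]]$ is a noetherian local domain of Krull dimension at most $3f$, and $\Ext^i_{k[[U]]}(k,k[[U]])=0$ for $i<3f$; see \cite{AB}. Put $\Lambda=k[[I_1]]$. Let $\fm\subset\Lambda$ and $\fn\subset k[[K_1]]$ be the maximal ideals.

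If $Y$ is admissible, then $Y^\vee=\Hom_k(Y,k)$ is a finitely generated $\Lambda$-module. Its rank is denoted $\rk Y$ and is additive in exact sequences. A representation of $G$ will be called \emph{$K$-injective} if it is admissible and is injective as a smooth representation of $K$. It is then injective over $I$, $N$ and $I_1$ as well, and its dual is free over $\Lambda$. Consequently,
\begin{equation}\label{eq:positive}
\text{a non-zero quotient of a $K$-injective representation has positive rank.}
\end{equation}
By \cite[Corollary~9.11]{BP}, every admissible representation of $G$ embeds in a $K$-injective one. (In the representation given there, take the subspace on which the center acts by $\zeta$.)

Suppose that $M$ is the dual of an admissible representation of $G$. Kohlhaase \cite[\S3]{Ko} shows that $E^i(M)=\Ext^i_\Lambda(M,\Lambda)$ is naturally the dual of an admissible representation of $G$, with the inverse central character, and that the $E^i$ form a $\delta$-functor. Put $M^*=E^0(M)$. For every compact open subgroup $H$ there is a canonical identification $M^*=\Hom_{k[[H]]}(M,k[[H]])$. Thus a $k[[H]]$-linear map $M\to M'$ has a $k[[H]]$-linear transpose $M'^*\to M^*$, which does not change when $H$ is shrunk. If $M'$ is projective over $k[[H]]$, then transposition is bijective.

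\subsection{Two-sided ideals}\label{sec:ideals}

\begin{thm}\label{thm:ideals}
For $U\in\{K_1,I_1\}$, every non-zero two-sided ideal of $k[[U]]$ has finite codimension.
\end{thm}

Let $H$ be an open subgroup of $K_1$. If $\varphi\colon H\to k$ is locally constant, then $g\mapsto\varphi(g)g$ extends to a continuous linear operator $\partial_\varphi$ on $k[[H]]$. It is a derivation if $\varphi$ is a homomorphism to $\F_p$.

\begin{lem}\label{lem:derivation}
Let $P$ be a prime ideal of $k[[H]]$ of infinite codimension. There is a non-zero continuous homomorphism $\chi\colon H\to\F_p$ such that $\partial_\chi P\subseteq P$.
\end{lem}

\begin{proof}
Let $Q$ be the simple artinian ring of fractions of $S=k[[H]]/P$, and let $C$ be the center of $Q$. The group $H$ is $p$-valuable. Hence the topology of $k[[H]]$ is defined by a complete filtration whose graded ring is a commutative polynomial ring; see \cite{La} and \cite[\S6.2]{Ar}. We apply \cite[Theorem~C]{Ar} to the induced filtration on $S$. It gives a submultiplicative ultrametric norm $|\cdot|$ on $Q$ such that $k[[H]]\to Q$ is continuous and $|x|\leq1$ for all $x\in S$.

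\emph{Spectral radii.}
For $X$ in the Lie algebra, close to $0$, put $y(X)=\exp(X)-1\in Q$. Let $\fL$ be the Lie lattice of $K_1$, multiplied by a power of $p$ so large that $\exp\fL\subseteq H$ and $|y(X)|\leq1/2$ on $\fL$. We have $y(p^rX)=y(X)^{p^r}$, and $y(aX)\in y(X)S$ for $a\in\Z_p$. For $X,Y\in\fL$ the Campbell--Hausdorff formula gives
\begin{equation}\label{eq:CH}
\exp(p^rX)\exp(p^rY)\in\exp(p^r(X+Y))\exp(p^{2r}\fL),
\end{equation}
and the elements of $\exp(p^{2r}\fL)$ are within $2^{-p^{2r}}$ of $1$. It follows that the spectral radius $\varrho(X)=\lim_r|y(X)^{p^r}|^{1/p^r}\leq1/2$ satisfies
\[ \varrho(aX+bY)\leq\max(\varrho(X),\varrho(Y)),\quad \varrho(pX)=\varrho(X)^p,\quad \varrho(\Ad(g)X)=\varrho(X) \]
for $a,b\in\Z_p$ and $g\in H$. The zeros of $\varrho$ therefore span an ideal of the Lie algebra, and either $\varrho=0$ or $\varrho$ vanishes only at $0$.

Suppose that $\varrho(X)=0$, and write $y=y(X)$. As $Q$ is artinian, $y^n=y^{2n}c$ for some $n\geq1$ and $c\in Q$. Then $y^n=y^{(j+1)n}c^j$ for all $j$, and the right side tends to $0$. So $y$ is nilpotent. If this held for a basis of $\fL$, an open subgroup of $H$ would map to $1$ in $Q$, and $S$ would be finite-dimensional. Hence $\varrho(X)>0$ for all $X\neq0$.

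\emph{Choice of an element.}
For $0<s<1$ let $V_s=\{\varrho\leq s\}/\{\varrho<s\}$. This is a finite $\F_p$-vector space on which $H$ acts unipotently. We claim that there are $X\in\fL$ and $s$ such that
\begin{equation}\label{eq:cocycle}
g\longmapsto\Ad(g)X-X
\end{equation}
takes values in $\{\varrho\leq s\}$ and induces a non-zero map $H\to V_s^H$. Start with any $X\neq0$, and let $s$ be the maximum of $\varrho$ on the image of \eqref{eq:cocycle}. It is attained because that image spans a finitely generated $\Z_p$-module, and it is positive because $X$ is not central. If $H$ acts trivially on $V_s$, we are done. Otherwise, replace $X$ by a lift of a non-zero element of $(V_s/V_s^H)^H$.

The induced map $H\to V_s^H$ is a homomorphism. Choose $Y_1,\dots,Y_m\in\fL$ lifting a basis of its image, and write it as $\sum_j\chi_jY_j$. The homomorphisms $\chi_j\colon H\to\F_p$ are linearly independent. Put $y_j=y(Y_j)$; its spectral radius is $s$.

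\emph{An asymptotic relation.}
Call a sequence $(a_r)$ in $Q$ \emph{negligible} if $\limsup|a_r|^{1/p^r}<s$. Negligible sequences are closed under sums and under multiplication by fixed elements of $Q$. Let $\gamma_r=\exp(p^rX)$. For $g\in H$ we have $\gamma_r^{-1}g\gamma_r=\exp(-p^rX)\exp(p^r\Ad(g)X)\,g$. By \eqref{eq:CH}, the sequence
\[ \gamma_r^{-1}g\gamma_r-g-\sum_jy_j^{p^r}\chi_j(g)g \]
is negligible. The estimate is uniform in $g$, since $\{\varrho<s\}$ is finitely generated over $\Z_p$. It therefore extends, by linearity and continuity, from $H$ to $k[[H]]$. For $x\in P$ the first two terms vanish in $Q$, so $\sum_jy_j^{p^r}\partial_{\chi_j}(x)$ is negligible.

The map $(\partial_{\chi_j})_j\colon P\to Q^m$ is a homomorphism of $k[[H]]$-bimodules. Let $\mathcal B$ be the right $Q$-span of its image. Regular elements of $S$ act injectively on $\mathcal B$ from the left, hence bijectively, so $\mathcal B$ is a $Q$-subbimodule. Since $Q$ is simple, $\mathcal B$ is spanned by $\mathcal B\cap C^m$. By the previous paragraph, $\mathcal B\cap C^m$ lies in the $C$-subspace
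\[ \mathcal N=\Big\{c\in C^m:\ \sum_jc_jy_j^{p^r}\text{ is negligible}\Big\}. \]
This subspace is proper, as it does not contain $(1,0,\dots,0)$. By \eqref{eq:CH}, the elements $y_j^{p^r}$ commute up to errors of norm at most $2^{-p^{2r}}$. Raising to the $p$-th power, we find that $(c_j)\in\mathcal N$ implies $(c_j^p)\in\mathcal N$. The reduced echelon basis of $\mathcal N$ therefore has entries in $\F_p$. So $\mathcal N$ lies in a hyperplane $\sum_ja_jc_j=0$ with $a_j\in\F_p$, and $\mathcal B$ satisfies the same equation. Take $\chi=\sum_ja_j\chi_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ideals}]
A non-zero ideal of the domain $\Lambda$ meets $k[[K_1]]$ non-trivially, so it suffices to treat $K_1$. Every ideal contains a product of primes containing it. It is thus enough to show that there is no pair $(H,P)$ with $H$ open in $K_1$ and $P$ a non-zero prime of $k[[H]]$ of infinite codimension. If there is one, choose it so that the length of $Q=\Frac(k[[H]]/P)$ is minimal.

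The functions $\varphi$ with $\partial_\varphi P\subseteq P$ form a $k$-algebra stable under left and right translations. So they are the locally constant functions on $H/H_0$, for a closed normal subgroup $H_0$. As $H$ is torsion-free with simple Lie algebra, $H_0$ is trivial or open. A non-zero $x\in P$ has non-zero image in some $k[H/H']$ with $H'$ open and normal. Hence $\partial_\varphi x$ has non-zero augmentation, and is a unit, for the characteristic function $\varphi$ of some coset of $H'$. It follows that $H_0$ is open.

Put $P_0=P\cap k[[H_0]]$. Then $P=\bigoplus_{g\in H/H_0}gP_0$, so $P_0$ is non-zero and has infinite codimension. The ring $k[[H_0]]/P_0$ is semiprime, since its nilradical generates a nilpotent ideal of $k[[H]]/P$. The latter ring is free over the former on both sides, so $\Frac(k[[H_0]]/P_0)$ embeds in $Q$. If $P_0$ were not prime, each simple factor of $\Frac(k[[H_0]]/P_0)$ would have smaller length than $Q$, as one sees by counting orthogonal idempotents. Some prime minimal over $P_0$ has infinite codimension, so this would contradict our choice. Thus $P_0$ is prime.

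Lemma~\ref{lem:derivation} now gives $0\neq\chi\colon H_0\to\F_p$ with $\partial_\chi P_0\subseteq P_0$. Its extension by zero is a function $\varphi$ on $H$ with $\partial_\varphi P\subseteq P$. But $\varphi$ is not constant on $H_0$, a contradiction.
\end{proof}

\subsection{Counting homomorphisms}
The next lemma is Stafford's argument \cite{St}.

\begin{lem}\label{lem:stafford}
Let $U\in\{K_1,I_1\}$. Every finitely generated torsion $k[[U]]$-module $M$ has a submodule of finite codimension generated by $3f$ elements.
\end{lem}

\begin{proof}
Modules of Krull dimension $0$ are finite-dimensional. So it suffices to show that if $M$ has Krull dimension at most $\kappa$, where $\kappa\geq1$, then $M/k[[U]]v$ has Krull dimension less than $\kappa$ for some $v$. We use induction on the length of $M$ modulo the modules of Krull dimension less than $\kappa$.

We may assume that $M$ is non-zero and has no non-zero submodule of Krull dimension less than $\kappa$. Let $M_0$ be a critical submodule. It is infinite-dimensional, hence faithful by Theorem~\ref{thm:ideals}. By induction, some $v\in M$ has the required property in $M/M_0$. Choose $a\neq0$ with $av=0$, and then $w\in M_0$ with $aw\neq0$. The module generated by $v+w$ meets $M_0$ non-trivially and has the same image in $M/M_0$ as the one generated by $v$. Since $M_0$ is critical, $v+w$ has the required property.
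\end{proof}

\begin{pro}\label{pro:count}
Let $(H,U)$ be one of $(K,K_1)$, $(I,I_1)$, $(N,I_1)$, and let $Y$ be an admissible representation of $H$. Let $(D_n)$ be a sequence of finite-dimensional representations of $H$ whose coinvariants satisfy $\dim(D_n)_U=o(\dim D_n)$. Then
\[ \dim\Hom_H(D_n,Y)=\Big(\frac{\rk Y}{[H:ZI_1]}+o(1)\Big)\dim D_n . \]
\end{pro}

\begin{proof}
Suppose first that $\rk Y=0$. Fix $s\geq1$ and apply Lemma~\ref{lem:stafford} to $(Y^\vee)^s$. Dually, there is a $U$-linear map $Y^s\to C^\infty(U,k)^{3f}$ whose kernel has finite dimension $c_s$. Hence
\[ s\dim\Hom_U(D_n,Y)\leq3f\dim D_n+c_s\dim(D_n)_U . \]
As $s$ is arbitrary, the claim follows in this case.

In general, let $\Lambda_H$ be the direct factor of $k[[H]]$ on which $Z$ acts by $\zeta^{-1}$. It is a crossed product of $\Lambda_U=k[[U]]$ by $H/ZU$. We claim that non-trivial elements of $H/ZU$ induce outer automorphisms of the skew field $\Frac\Lambda_U$. Suppose that $h\in H$ acts as conjugation by $u\in\Frac\Lambda_U$. Then $\{a\in\Lambda_U:au\in\Lambda_U\}$ is a non-zero two-sided ideal. By Theorem~\ref{thm:ideals}, $(\Lambda_U+\Lambda_Uu)/\Lambda_U$ is finite-dimensional. Since $\Ext^1(k,\Lambda_U)=0$, we get $u\in\Lambda_U$. The same holds for $u^{-1}$, so $h$ acts trivially on the maximal ideal of $\Lambda_U$ modulo its square. But $H/ZU$ acts faithfully on the Frattini quotient of $U$, which is $\mathfrak{sl}_2(\F_q)$ for $K_1$ and the sum of two root groups $\F_q$ for $I_1$. This proves the claim.

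It follows that $\Frac\Lambda_U\otimes_{\Lambda_U}\Lambda_H$ is a simple artinian ring, so its finitely generated modules are determined by their ranks. Put $c=[H:ZI_1]$. The modules $(Y^\vee)^c$ and $\Lambda_H^{\rk Y}$ have the same rank. Clearing denominators, we find $\Lambda_H$-linear maps between them, in both directions, with torsion cokernels. Dually, there are maps in both directions between $Y^c$ and $(\Ind_Z^H\zeta)^{\rk Y}$ whose kernels have rank zero. Since $\dim\Hom_H(D_n,\Ind_Z^H\zeta)=\dim D_n$, the first case gives both inequalities.
\end{proof}

We shall also need a fact from commutative algebra.

\begin{lem}\label{lem:baire}
Let $R=k[[x_1,\dots,x_d]]$ with $d\geq1$, and let $\mathcal X$ be the inverse limit of a sequence of surjections of $R$-modules $\mathcal X_i$ of finite length. If $\mathcal X$ is faithful, then it is not a torsion module.
\end{lem}

\begin{proof}
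Let $\fr$ be the maximal ideal of $R$. Recall that if a decreasing sequence of ideals has intersection contained in $\fr^n$, then one of its terms is contained in $\fr^n$. Hence $\mathcal C_n=\{h\in\mathcal X:\Ann(h)\not\subseteq\fr^n\}$ is closed. Suppose that $\mathcal X$ is torsion. Then $\mathcal X=\bigcup_n\mathcal C_n$, and some $\mathcal C_n$ has an interior point by Baire's theorem. As $\mathcal C_n-\mathcal C_n\subseteq\mathcal C_{2n}$, the set $\mathcal C_{2n}$ contains an open submodule. Therefore $\mathcal X=\mathcal C_m$ for some $m$.

Fix $i$ and choose $h\in\mathcal X_i$ with $\dim Rh$ maximal. Choose $a\notin\fr^m$ with $ah=0$. Then $ah'\in Rh$ for all $h'\in\mathcal X_i$. Otherwise, for general $\lambda\in k^\times$, the module $R(h+\lambda h')$, which contains $ah'$, would have larger dimension than $Rh$. So $a^2\mathcal X_i=0$. Thus $\Ann(\mathcal X_i)\not\subseteq\fr^{2m}$ for every $i$, and $\Ann(\mathcal X)\neq0$.
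\end{proof}

\subsection{A family of supersingular representations}
The graded ring $\gr_\fm\Lambda$ is generated by elements $y_j,z_j$ of degree one, for $0\leq j<f$. They are the symbols of elements of the augmentation ideals of the upper and the lower unipotent subgroups of $I_1$, respectively, and conjugation by $\Pi$ exchanges $y_j$ and $z_j$. The largest commutative quotient of $\gr_\fm\Lambda$ is the polynomial ring $k[y,z]$ in these $2f$ variables; see \cite[\S5.3]{BHHMS1}.

The following statement collects known results. It is our only input of global origin.

\begin{thm}\label{thm:family}
Suppose that $p$ is sufficiently large relative to $f$. There exist a complete noetherian local $k$-algebra $(A,\fa)$ with residue field $k$, which is a complete intersection of dimension $2f$, and a representation $\Omega$ of $G$ with a commuting action of $A$, such that $\Omega=\bigcup_n\Omega[\fa^n]$ and the following hold.
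\begin{enumerate}
\item $\Omega$ is $K$-injective and $\Omega^\vee$ is flat over $A$.
\item The representation $\pi=\Omega[\fa]$ is irreducible.
\item $E^i(\pi^\vee)=0$ for $i\neq2f$, and $E^{2f}(\pi^\vee)$ is a twist of $\pi^\vee$.
\item $\gr_\fm\pi^\vee$ is a finite direct sum of modules $k[y,z]/(t_0,\dots,t_{f-1})$ with $t_j\in\{y_j,z_j,y_jz_j\}$. In at least one summand, $t_j=y_jz_j$ for some $j$.
\end{enumerate}
\end{thm}

\begin{proof}[References]
Take a sufficiently generic irreducible two-dimensional mod $p$ representation of the absolute Galois group of $F$. This is where $p$ must be large. Let $M_\infty$ be the associated minimal patched module with fixed central character; see \cite{CEGGPS} and \cite[\S6]{DL}. Both values of the central character at $-1$ occur, so after a twist we may assume that it lifts $\zeta$. The module $M_\infty$ carries an action of power series rings $S_\infty\to R_\infty$, whose dimensions differ by $2f$, and it is finite projective over $S_\infty[[K]]$.

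The special fiber of $M_\infty$ over $R_\infty$ has Gelfand--Kirillov dimension $f$, and hence $M_\infty$ is flat over $R_\infty$; see \cite[\S8]{BHHMS1} and \cite{GN}. We take $A$ and $\Omega^\vee$ to be the reductions of $R_\infty$ and $M_\infty$ modulo the maximal ideal of $S_\infty$, with scalars extended to $k$. A regular system of parameters of $S_\infty$ is regular on $M_\infty$, hence on $R_\infty$. So $A$ is a complete intersection of dimension $2f$, and (1) holds.

Statement (2) is the irreducibility theorem of \cite[\S\S3.3--3.4]{BHHMS2}. Statement (3) is the self-duality theorem of \cite[\S8]{HW}; see also \cite[\S3.4]{BHHMS2}. Statement (4) is \cite[Theorem~2.1.2]{BHHMS3}, together with the list of the ideals $(t_0,\dots,t_{f-1})$ in \cite[\S3.3.1]{BHHMS2}.
\end{proof}

We fix $A$, $\Omega$ and $\pi$, and put $M=\Omega^\vee$. By flatness, $A$ acts faithfully on $\Omega$. The next lemma uses Gabriel's duality in the manner of \cite{Pa13}.

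\begin{lem}\label{lem:lattice}
Let $\Xi$ be a $K$-injective representation of $G$, with any central character, carrying a faithful commuting action of $A$. Suppose that $\Xi=\bigcup_n\Xi[\fa^n]$ and that $\Xi[\fa]$ is irreducible. Then there is a subring $R=k[[x_1,\dots,x_{2f}]]$ of $A$, over which $A$ is finite free, such that
\begin{enumerate}
\item every subrepresentation of $\Xi$ is stable under $R$;
\item every subquotient of $\Xi$ of rank zero is killed by a non-zero element of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
The subquotients of direct sums of copies of $\Xi$ form a locally finite Grothendieck category. Its only simple object is $\Xi[\fa]$, which has endomorphism ring $k$. Let $J$ be the injective envelope of $\Xi[\fa]$ in this category. By \cite[Chapter~IV, \S4]{Ga}, the functor $\omega=\Hom_G(-,J)$ is an exact anti-equivalence with the category of pseudocompact modules over the local ring $\End_G(J)$.

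We have $\omega(\Xi)/\fa^n\omega(\Xi)=\omega(\Xi[\fa^n])$, and $\omega(\Xi)$ is the inverse limit of these modules. For $n=1$ the quotient is $k$. So $\omega(\Xi)$ is a cyclic $A$-module. It is faithful, and we identify it with $A$. The ring $\End_G(J)$ acts $A$-linearly, hence through a closed subalgebra $A_0\subseteq A$. Put $\fa_0=A_0\cap\fa$. The module $A/\fa_0A$ corresponds to the socle of $\Xi$, which has finite length by admissibility. Thus $\fa_0A$ is $\fa$-primary, and the vector space $\fa_0$ contains a system of parameters $x_1,\dots,x_{2f}$ of $A$. Put $R=k[[x_1,\dots,x_{2f}]]\subseteq A_0$. Since $A$ is Cohen--Macaulay, it is finite free over $R$. Subrepresentations of $\Xi$ correspond to $A_0$-submodules of $A$, which proves (1).

Let $\tau$ be a subquotient of $\Xi$ on which $R$ acts faithfully. Then $\omega(\tau)\otimes_R\Frac R$ is a non-zero finitely generated module over the commutative artinian ring $A_0\otimes_R\Frac R$, so it has a non-zero map to that ring. Clearing denominators gives a non-zero $A_0$-linear map $\omega(\tau)\to A$, and hence a non-zero map $\Xi\to\tau$. By \eqref{eq:positive}, $\rk\tau>0$.
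\end{proof}

From now on $R$ is the ring given by Lemma~\ref{lem:lattice} for $\Xi=\Omega$. Since $M$ is flat over $R$, every non-zero $x\in R$ acts surjectively on $\Omega$.

\begin{lem}\label{lem:dual}
Let $M'\subseteq M^*$ be a $G$-stable $\Lambda$-submodule such that $M^*/M'$ is torsion over $\Lambda$. Then $xM^*\subseteq M'$ for some non-zero $x\in R$.
\end{lem}

\begin{proof}
Let $\Xi$ be the representation dual to $M^*$. It is $K$-injective. The ring $A$ acts faithfully on $M^*$ by transposition, and $\fa$ acts nilpotently modulo $\fm$, so $\Xi=\bigcup_n\Xi[\fa^n]$.

Put $\overline M=M/(x_1,\dots,x_{2f})M$. It has finite length and all its constituents are $\pi^\vee$. By Theorem~\ref{thm:family}(3), the functor $E^{2f}$ is exact on such modules. The $x_i$ form a regular sequence on the free $\Lambda$-module $M$, so the connecting maps give
\[ M^*/(x_1,\dots,x_{2f})M^*\simeq E^{2f}(\overline M),\qquad\text{and hence}\qquad M^*/\fa M^*\simeq E^{2f}(\overline M[\fa]). \]
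The module $\overline M$ is flat over the Gorenstein artinian ring $A/(x_1,\dots,x_{2f})$, so $\overline M[\fa]\simeq\pi^\vee$. Thus $\Xi[\fa]$ is a twist of $\pi$, and Lemma~\ref{lem:lattice} applies to $\Xi$. It provides a non-zero-divisor $a\in A$ with $aM^*\subseteq M'$. As $A$ is finite over $R$, the ideal $aA$ contains a non-zero element of $R$.
\end{proof}

\section{Gluing}

\subsection{Construction}
For admissible representations $W$ and $Y$ of $G$, put
\[ \cH(W,Y)=\Hom_I(W,Y)\big/\big(\Hom_K(W,Y)+\Hom_N(W,Y)\big). \]
This is functorial in both variables. Each $\Hom$ space here is a countable inverse limit of finite-dimensional spaces, obtained by restricting to the invariants of congruence subgroups in $W$. Continuous linear maps between such spaces have closed image, so $\cH(W,Y)$ is a space of the same kind.

\begin{dfn}
Let $X$ be a finitely generated admissible representation. An admissible representation $\Sigma$ is \emph{reachable from $X$} if there is an exact sequence
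\[ 0\to\Sigma\to X'\to X^s\to0 \]
with $s\geq0$ and $X'$ finitely generated.
\end{dfn}

Note that $X'$ is admissible. Finite direct sums and quotients of reachable representations are reachable. In particular, so is the sum of two reachable subrepresentations of a given representation.

\begin{lem}\label{lem:glue}
Let $X$ be finitely generated and admissible, let $W\subseteq X$ be a subrepresentation, and let $\Theta$ be $K$-injective. For every $h\in\Hom_I(W,\Theta)$ there is a subrepresentation $\Sigma\subseteq\Theta$, reachable from $X$, such that the image of $h$ in $\cH(W,\Theta/\Sigma)$ is zero.
\end{lem}

\begin{proof}
Extend $h$ to an $I$-linear map $X\to\Theta$. Let $u$ be the automorphism $(v,w)\mapsto(v,w+h(v))$ of $X\oplus\Theta$. Let $K$ act diagonally, and let $N$ act by the conjugate under $u$ of the diagonal action. The two actions agree on $I$. They therefore define a smooth representation $X_h$ of $G=K*_IN$, which is an extension of $X$ by $\Theta$.

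Let $X'\subseteq X_h$ be generated by lifts of finitely many generators of $X$, and put $\Sigma=X'\cap\Theta$. Then $\Sigma$ is reachable. Moreover $X'/\Sigma$ maps isomorphically onto $X$, so it is the graph of a linear map $h_0\colon X\to\Theta/\Sigma$. The graph is stable under $K$, so $h_0$ is $K$-linear. It is stable under $N$, so $h_0-h$ is $N$-linear. Now restrict to $W$.
\end{proof}

\begin{lem}\label{lem:criterion}
Let $W\subseteq X$ and $\Theta$ be as in Lemma~\ref{lem:glue}. Suppose that for every non-zero quotient $Y$ of $\Theta$ there is an $h\in\Hom_I(W,\Theta)$ whose image in $\cH(W,Y/\tau)$ is non-zero for all subrepresentations $\tau\subseteq Y$ of rank zero. Then $\Theta$ is reachable from $X$.
\end{lem}

\begin{proof}
Choose a reachable subrepresentation $\Sigma_0\subseteq\Theta$ of maximal rank, and suppose that $Y=\Theta/\Sigma_0$ is non-zero. Take $h$ as in the hypothesis and $\Sigma$ as in Lemma~\ref{lem:glue}. The sum $\Sigma_0+\Sigma$ is reachable, so $\tau=(\Sigma_0+\Sigma)/\Sigma_0$ has rank zero. But $h$ vanishes in $\cH(W,Y/\tau)$.
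\end{proof}

\subsection{Existence of gluing classes}
The next result can be viewed as a quantitative form, for $\pi$, of the failure of finite presentation proved in \cite{Sch,Wu}.

\begin{pro}\label{pro:infinite}
Let $\Theta$ be $K$-injective and let $\Theta\to Y$ be a surjection with $Y\neq0$. Then the image of $\Hom_I(\pi,\Theta)$ in $\cH(\pi,Y)$ is infinite-dimensional.
\end{pro}

\begin{proof}
Put $D_n=\pi[\fm^n]$ and $D'_n=\pi[\fn^n]$. Then $D_n$ is stable under $N$, the space $D'_n$ is stable under $K$, and $D_n\subseteq D'_n$. We first compare their dimensions.

For $J\subseteq\{0,\dots,f-1\}$, consider the coordinate $f$-plane with coordinates $y_j$ for $j\in J$ and $z_j$ for $j\notin J$. By Theorem~\ref{thm:family}(4), the module $\gr_\fm\pi^\vee$ is supported on the union of these planes. Let $m_J$ be its multiplicity along the plane indexed by $J$. The action of $\Pi$ shows that $m_J=m_{J^c}$. We have
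\[ \dim D_n=\frac{n^f}{f!}\sum_Jm_J+O(n^{f-1}). \]
The group $K_1$ contains the lower unipotent subgroup of $I_1$ and the $p$-th powers in the upper one. So $y_j^p$ and $z_j$ are symbols of elements of $\fn$. If $\mathfrak b$ is the ideal of $k[y,z]$ that they generate, then the graded module of $\fn^n\pi^\vee$ contains $\mathfrak b^n\gr_\fm\pi^\vee$. The associativity formula for multiplicities gives
\[ \dim D'_n\leq\frac{n^f}{f!}\sum_Jm_Jp^{|J|}+O(n^{f-1})=\frac{n^f}{f!}\sum_Jm_J\frac{p^{|J|}+p^{f-|J|}}2+O(n^{f-1}). \]
Now $p^{|J|}+p^{f-|J|}\leq q+1$, with strict inequality when $0<|J|<f$. By the last sentence of Theorem~\ref{thm:family}(4), $m_J>0$ for two sets $J$ differing in one element. As $f\geq2$, one of them satisfies $0<|J|<f$. Hence there is an $\varepsilon>0$ such that
\begin{equation}\label{eq:ratio}
\frac{\dim D'_n}{q+1}\leq\Big(\frac12-\varepsilon\Big)\dim D_n\qquad\text{for all large }n.
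\end{equation}

The space $(D_n)_{I_1}$ is dual to the socle of $\pi^\vee/\fm^n\pi^\vee$. Passing to graded modules, its dimension is at most $\dim\gr_\fm^{n-1}\pi^\vee+O(1)=O(n^{f-1})$. The same argument, with $\fn$ in place of $\fm$, bounds $(D'_n)_{K_1}$. So Proposition~\ref{pro:count} applies to both sequences.

Put $r=\rk Y/[I:ZI_1]$, which is positive by \eqref{eq:positive}. Let $\Sigma$ be the kernel of $\Theta\to Y$. Every $I$-linear map $D_n\to\Theta$ extends to $\pi$. So the image of $\Hom_I(\pi,\Theta)$ in $\Hom_I(D_n,Y)$ has dimension
\[ \dim\Hom_I(D_n,\Theta)-\dim\Hom_I(D_n,\Sigma)=(r+o(1))\dim D_n . \]
By \eqref{eq:ratio}, the image of $\Hom_K(\pi,Y)+\Hom_N(\pi,Y)$ in the same space has dimension at most
\[ \dim\Hom_K(D'_n,Y)+\dim\Hom_N(D_n,Y)\leq\Big(r\Big(\frac12-\varepsilon\Big)+\frac r2+o(1)\Big)\dim D_n . \]
The difference tends to infinity.
\end{proof}

\subsection{Cyclic admissible representations}
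We apply Lemma~\ref{lem:criterion} twice. The first time, $R$ acts on the target.

\begin{pro}\label{pro:first}
The representation $\Omega$ is reachable from $\pi$.
\end{pro}

\begin{proof}
Take $W=X=\pi$ and $\Theta=\Omega$, and let $Y$ be a non-zero quotient of $\Omega$. By Lemma~\ref{lem:lattice}(1), the ring $R$ acts on $Y$ and hence on $\cH(\pi,Y)$. Let $\mathcal X$ be the image of $\Hom_I(\pi,\Omega)$ in $\cH(\pi,Y)$. It is a countable inverse limit of $R$-modules of finite length.

If $0\neq x\in R$, then the composite $\Omega\xrightarrow{x}\Omega\to Y$ is surjective. Proposition~\ref{pro:infinite}, applied to this composite, shows that $x\mathcal X\neq0$. By Lemma~\ref{lem:baire}, some $h\in\Hom_I(\pi,\Omega)$ has a class in $\cH(\pi,Y)$ that is not $R$-torsion.

Let $\tau\subseteq Y$ have rank zero. By Lemma~\ref{lem:lattice}(2), there is a non-zero $x\in R$ such that $x\colon Y\to Y$ factors through $Y/\tau$. As $xh\neq0$ in $\cH(\pi,Y)$, the image of $h$ in $\cH(\pi,Y/\tau)$ is non-zero.
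\end{proof}

The second time, $R$ acts on $\cH(\Omega,Y)$ through the source. The following lemma replaces Lemma~\ref{lem:lattice}(2).

\begin{lem}\label{lem:source}
Let $Y$ be an admissible representation of $G$ and let $\tau\subseteq Y$ be a subrepresentation of rank zero. The kernel of $\cH(\Omega,Y)\to\cH(\Omega,Y/\tau)$ is a torsion $R$-module.
\end{lem}

\begin{proof}
Put $L=Y^\vee$ and $L_0=(Y/\tau)^\vee\subseteq L$. Since $L/L_0$ is torsion over $\Lambda$, the restriction map $L^*\to L_0^*$ is injective and has torsion cokernel. For $H\in\{K,I,N\}$ the module $M$ is projective over $k[[H]]$. Duality and transposition therefore identify
\[ \Hom_H(\Omega,Y)=\Hom_{k[[H]]}(M^*,L^*),\qquad\Hom_H(\Omega,Y/\tau)=\Hom_{k[[H]]}(M^*,L_0^*). \]

Let $h\colon M^*\to L^*$ represent a class in the kernel. Then $h=h_0-h_1$ for maps $h_0,h_1\colon M^*\to L_0^*$ that are $K$-linear and $N$-linear, respectively. They induce the same map $M^*\to L_0^*/L^*$, which is thus $G$-equivariant. By Lemma~\ref{lem:dual}, its kernel contains $xM^*$ for some non-zero $x\in R$. So $h_0x$ and $h_1x$ take values in $L^*$, and $hx=h_0x-h_1x$ is zero in $\cH(\Omega,Y)$.
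\end{proof}

By Proposition~\ref{pro:first}, we may fix an exact sequence
\begin{equation}\label{eq:X0}
0\to\Omega\to X_0\to\pi^a\to0
\end{equation}
with $X_0$ finitely generated and admissible.

\begin{thm}\label{thm:main}
Every $K$-injective representation $\Theta$ of $G$ is reachable from $X_0$.
\end{thm}

\begin{proof}
We apply Lemma~\ref{lem:criterion} with $W=\Omega$ and $X=X_0$. Let $Y$ be a non-zero quotient of $\Theta$, and let $\mathcal X$ be the image of $\Hom_I(\Omega,\Theta)$ in $\cH(\Omega,Y)$. It is a countable inverse limit of $R$-modules of finite length. By Lemmas~\ref{lem:baire} and~\ref{lem:source}, it suffices to show that $\mathcal X$ is faithful.

Let $0\neq x\in R$. The map $x$ is surjective on $\Omega$, and $\Omega$ is a union of subrepresentations of finite length. So there is a subrepresentation $W_1\subseteq\Omega$ of finite length with $xW_1=\pi$. Let $W_0$ be the kernel of $x\colon W_1\to\pi$.

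We claim that $x^*\colon\cH(\pi,Y)\to\cH(W_1,Y)$ has finite-dimensional kernel. Suppose that $h\in\Hom_I(\pi,Y)$ and that $hx=h_0-h_1$ on $W_1$, where $h_0$ is $K$-linear and $h_1$ is $N$-linear. Then $h_0$ and $h_1$ agree on $W_0$ and define an element of $\Hom_G(W_0,Y)$. If this element is zero, both maps factor through $\pi$, and $h$ vanishes in $\cH(\pi,Y)$. Hence the kernel of $x^*$ has dimension at most $\dim\Hom_G(W_0,Y)$. This is finite, because $W_0$ is finitely generated and $Y$ is admissible.

By Proposition~\ref{pro:infinite}, some $h\in\Hom_I(\pi,\Theta)$ has a class outside the kernel of $x^*$. Extend $h$ to an $I$-linear map $\Omega\to\Theta$. The class of $hx$ in $\cH(\Omega,Y)$ has non-zero restriction to $W_1$. Thus $x\mathcal X\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Embed $V$ in a $K$-injective representation $\Theta$, as in \S\ref{sec:notation}. Theorem~\ref{thm:main} gives an exact sequence
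\[ 0\to\Theta\to X\to X_0^b\to0 \]
with $X$ finitely generated and admissible. It remains to show that $X$ is cyclic.

By \eqref{eq:positive}, neither $\Theta$ nor $\Omega$ has a non-zero finite-dimensional quotient. The same is true of $\pi$, and hence of $X$ by \eqref{eq:X0}. Let $\overline X$ be the quotient of $X$ by the intersection of its maximal subrepresentations. Since $X$ is artinian, $\overline X$ is a finite direct sum of irreducible representations. Each of them is infinite-dimensional and has endomorphism ring $k$. By Jacobson's density theorem, $\overline X$ is generated by one vector. A lift of this vector lies in no maximal subrepresentation of $X$. As $X$ is finitely generated, the lift generates $X$.
\end{proof}

\begin{rem}\label{rem:hyp}
The hypothesis $f\geq2$ is used only in the inequality \eqref{eq:ratio}. The restriction to unramified fields and large primes comes from Theorem~\ref{thm:family}, and we do not know whether Theorem~\ref{thm:intro} holds without it. Note also that the representations $X$ constructed here have $\pi$ as a quotient. Our argument gives no information about irreducible representations.
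\end{rem}

\subsection{Ordinary parts}

\begin{proof}[Proof of Corollary~\ref{cor:ord}]
The representation $V=\Ind_{\overline B}^{\GL_2(F)}\xi$ is admissible and has a central character. By Theorem~\ref{thm:intro} it embeds in a cyclic admissible representation $X$. The functor $\Ord_B$ is left exact and $\Ord_BV\simeq\xi$; see \cite{Em,Vi}. Hence $\xi\subseteq\Ord_BX$.

For the last assertion, observe that the quotient of $T$ by the center and the powers of $\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$ is $\cO^\times$. Take $\xi=C^\infty(\cO^\times,k)$. It is admissible, and no open subgroup of $T$ acts trivially on it. Since $T$ is abelian, every finitely generated smooth representation of $T$ is fixed by an open subgroup. So $\Ord_BX$ is not finitely generated.
\end{proof}

\begin{exm}
Let $\Gamma$ be a discrete cocompact subgroup of $\mathrm{PGL}_2(F)$. The space $C^\infty(\Gamma\backslash\mathrm{PGL}_2(F),k)$ of mod $p$ automorphic forms of all levels at $p$ is admissible. By Theorem~\ref{thm:intro}, the whole space lies in the span of the translates of one vector in a larger admissible representation.
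\end{exm}

\end{document}
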